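# Global and generic regularity of the free boundary in the parabolic fractional obstacle problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the obstacle problem for $\partial_t+(-\Delta)^s$ that describes American options driven by a stable process. For every $s\in(0,1)$ and in every dimension, we prove that the whole free boundary, singular points included, is the graph $t=\Gamma(x)$ of a semiconcave $C^{1,\alpha}$ function. The singular points are exactly the critical points of $\Gamma$. For almost every time the singular set is empty if $n\le3$, and has zero $\mathcal H^{n-3}$ measure if $n\ge4$. For $s\ge\frac12$, the free boundary was previously understood only near regular points. An example shows that $\alpha\le 2-2s$ is necessary when $s>\frac34$.

## 1. Introduction

Let $s\in(0,1)$ and $L=-(-\Delta)^s$. We consider
$$\min\{\partial_tu-Lu,\;u-\varphi\}=0\ \text{ in }\mathbb R^n\times(0,\infty),\qquad u(\cdot,0)=\varphi. \tag{1.1}$$
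The free boundary is $\mathcal F=\partial\{u>\varphi\}\cap\{t>0\}$. We write $Q_r(x_0,t_0)=B_r(x_0)\times(t_0-r^{2s},t_0+r^{2s})$. For an integer $\ell\ge2$ we use the following hypothesis.

**(A$_\ell$)** $\varphi\in C^{\ell+2}(\mathbb R^n)$ has bounded derivatives of orders $1,\dots,\ell+2$. If $s\le\frac12$, it also has compact support.

For $s>\frac12$, (A$_2$) is exactly the hypothesis of [BFR].

### Previous results

Caffarelli and Figalli [CF] proved that $u$ is $C^{1+s}$ in $x$ and that $\partial_tu$ is Hölder continuous.

For $s\ge\frac12$, a point $z_0\in\mathcal F$ is called *singular* if $\sup_{Q_r(z_0)}(u-\varphi)=O(r^{2-\varepsilon})$ for all $\varepsilon>0$, and *regular* otherwise. For $s>\frac12$, Barrios, Figalli and Ros-Oton [BFR] proved that the regular set is open in $\mathcal F$ and is a $C^{1,\alpha}$ hypersurface. Kukuljan [Ku] improved this to $C^{2,\alpha}$. Figalli, Ros-Oton and Serra [FRS1] proved the $C^{1,\alpha}$ result for $s=\frac12$, and for more general kernels. To our knowledge, for $s\geq\frac12$ nothing was known about the shape of $\mathcal F$ at singular points or about how often they occur.

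For $s<\frac12$ the time derivative dominates. In that range Ros-Oton and Torres-Latorre [RT] proved, for general kernels, that $\mathcal F$ is a $C^{1,\alpha}$ graph $t=\Gamma(x)$. They defined singular points by $\nabla\Gamma=0$ and showed that the singular set is $\mathcal H^{n-1}$-null for almost every time.

### New results

Since $u$ is nondecreasing in $t$, we have $\{u>\varphi\}=\{t>\Gamma(x)\}$, where
$$\Gamma(x)=\sup\{t\ge0:\ u(x,t)=\varphi(x)\}\in[0,\infty].$$
Let $\mathcal U=\{0<\Gamma<\infty\}$.

**Theorem A.** *Let $n\ge1$ and $s\in(0,1)$, and assume* (A$_2$)*.*

1. *The set $\mathcal U$ is open and $\mathcal F$ is the graph of $\Gamma$ over $\mathcal U$.*
2. *$\Gamma$ is locally semiconcave in $\mathcal U$.*
3. *$\Gamma\in C^{1,\alpha}_{\rm loc}(\mathcal U)$ for some $\alpha=\alpha(n,s)>0$.*
4. *A point $(x,\Gamma(x))\in\mathcal F$ is singular if and only if $\nabla\Gamma(x)=0$.*

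For $s<\frac12$, parts 1 and 3 are due to [RT] and part 4 is the definition. The rest is new.

Put $\Sigma=\{x\in\mathcal U:\nabla\Gamma(x)=0\}$. The singular set at time $t$ is $\Sigma_t=\Sigma\cap\{\Gamma=t\}$. We call a set *$d$-rectifiable* if it is covered by an $\mathcal H^d$-null set and countably many Lipschitz images of $\mathbb R^d$.

**Theorem B.** *Let $s\in(0,1)$ and assume* (A$_\ell$) *with $\ell\ge3$. Let $\Sigma^\ell$ be the set of $x\in\Sigma$ such that $\Gamma(y)-\Gamma(x)=O(|y-x|^\ell)$ as $y\to x$.*

1. *$\Sigma\setminus\Sigma^\ell$ is $(n-1)$-rectifiable.*
2. *If $n\le3$, then $\Sigma_t=\emptyset$ for almost every $t>0$. If $n\ge4$, then $\mathcal H^{n-3}(\Sigma_t)=0$ for almost every $t>0$.*
3. *The set $\Gamma(\Sigma)$ of singular times has Hausdorff dimension at most $\max\{\frac{n-1}2,\frac n\ell\}$.*

Thus for $n\le3$ and almost every $t$, the whole exercise boundary $\partial\{u(\cdot,t)>\varphi\}$ is a $C^{1,\alpha}$ hypersurface of regular points. For $s<\frac12$, part 2 improves the bound of [RT] by two dimensions.

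**Theorem C.** *Let $s>\frac34$ and $n\ge1$. There is an obstacle satisfying* (A$_\ell$) *for all $\ell$ such that $0\in\Sigma$ and $\Gamma(x)\le\Gamma(0)-c|x_1|^{3-2s}$ near $0$, with $c>0$. In particular, $\Gamma\notin C^{1,\beta}_{\rm loc}$ for any $\beta>2-2s$.*

We do not determine the best $\alpha$, nor whether $\Sigma_t=\emptyset$ for almost every $t$ when $n\ge4$.

### Related problems and method

For the classical Stefan problem the analogue of Theorem A is false: $\Gamma$ is not $C^1$ at singular points of the top stratum [FRT]. For that problem, regularity at almost every time is known for $n\le4$ [FRS2, Co]. For the thin Stefan problem, which is governed by the local heat equation, Carducci, Colombo and Torres-Latorre [CCT] recently obtained a $C^1$ graph, and generic regularity in thin dimension at most three. For generic regularity in the elliptic fractional problem, see [CC]. These generic regularity results rest on monotonicity formulas for the analysis of blow-ups. As stressed in [BFR], no such formulas are known for (1.1).

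Our approach is to treat, at each scale $r$, the jumps longer than about $r$ as a source term. For $\partial_tu$ this source is positive and of constant order on cylinders of size $r$. We then improve, from scale to scale, the oscillation of $\nabla(u-\varphi)/\partial_tu$ together with the oscillation of the quotient of the two sources. This gives a boundary Harnack estimate that assumes nothing about the geometry of the contact set. At singular points, the same splitting gives a dichotomy: either $\Gamma$ has a polynomial expansion, or $\Sigma$ is very close to a hyperplane at every small scale.

Several ideas come from earlier work. Proving $C^{1,\alpha}$ regularity through quotients of derivatives goes back to [AC]. Long jumps give elliptic boundary Harnack principles in arbitrary open sets in [BKK, RS]. Lemma 2.2 adapts Caffarelli's classical barrier argument for directional monotonicity; compare [BFR, Section 5]. Combining a dimension bound in space with a flatness bound in time is the strategy of [FRS2].

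## 2. Comparison with the time derivative

We assume (A$_2$) throughout and put
$$v=u-\varphi,\qquad w=\partial_tv,\qquad g=L\varphi,\qquad\Omega=\{v>0\},\qquad H=\partial_t-L .$$
The kernel of $L$ is $K(y)=c_{n,s}|y|^{-n-2s}$. Under (A$_\ell$), $g$ is $C^\ell$ and bounded with its derivatives up to order $\ell$. We assume $\Omega\neq\emptyset$, since otherwise there is nothing to prove. A constant is *universal* if it depends only on $n$ and $s$.

### 2.1. Known facts

**(K1)** The function $v$ is bounded and Lipschitz on each strip $\mathbb R^n\times[0,T]$, and $w\ge0$. On $\mathbb R^n\times[\varepsilon,T]$, both $w$ and $Lv$ are Hölder continuous, and $Lv$ is $C^{1-s}$ in $x$ [CF, Theorem 2.1 and Lemma 3.2]. Hence, for $t>0$, $v$ is $C^{1+s}$ in $x$ and $C^1$ in $(x,t)$. The inequality $Hv\ge g$ holds pointwise, with equality in $\Omega$.

**(K2)** $D^2_{x,t}v\ge-C$ on each strip [BFR, Lemma 2.1], [RT, Proposition 2.4 and Remark 2.5].

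Since $v\geq 0$ is $C^1$, both $w$ and $\nabla v$ vanish off $\Omega$ for $t>0$. In $\Omega$ we have $Hw=0$ and $H\nabla v=\nabla g$. Off $\Omega$, the inequality $Hv\ge g$ reads
$$g(x)+\int K(y)\,v(x+y,t)\,dy\le0. \tag{2.1}$$

Differential inequalities for bounded continuous functions are understood in the sense of distributions. We use two standard facts.

**(T1)** Let $A$ be $L$ or one of the operators $L_r$ defined below. Let $O$ be open and let $F\ge0$ be continuous. If $(\partial_t-A)V\le F$ in $O\cap\{V>0\}$, then $(\partial_t-A)V_+\le F$ in $O$.

Indeed, $(V-\varepsilon)_+$ satisfies the inequality in $\{V>0\}$ by Kato's inequality, and trivially in $\{V<\varepsilon\}$. These open sets cover $O$, and we let $\varepsilon\to0$.

**(T2)** A bounded continuous subsolution of $HV=F$ in a strip lies below the solution with the same initial data given by Duhamel's formula. The heat kernel satisfies $p_\sigma(y)\le C\sigma(\sigma^{1/(2s)}+|y|)^{-n-2s}$ [BG].

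In particular, for $t,\sigma>0$,
$$Hw\le0\ \text{ in }\mathbb R^n\times(0,\infty),\qquad w(\cdot,t+\sigma)\le p_\sigma*w(\cdot,t). \tag{2.2}$$
Here and below, $*$ is convolution in $x$.

**Lemma 2.1.** *For every $t>0$, $w(\cdot,t)\not\equiv0$.*

*Proof.* If $g\le0$ everywhere, (T1) and (T2) give $v\equiv0$. So $g>0$ on some ball $B$, and $B\times(0,\infty)\subset\Omega$ by (2.1). Given $t>0$, there are therefore $x\in B$ and $t'\in(0,t)$ with $w(x,t')>0$.

Take $0\le\eta\in C_c^\infty(B)$ with $\eta(x)>0$. Since $L\eta>0$ wherever $\eta=0$, we have $L\eta\ge-C\eta$ in $\mathbb R^n$. Hence $\frac d{dt}\int w\eta=\int wL\eta\ge-C\int w\eta$, and $\int w\eta$ stays positive after time $t'$. ∎

### 2.2. Splitting the operator

Fix a smooth convex function $\chi:[0,\infty)\to(0,\infty)$ that is constant near $0$ and satisfies $\chi(\rho)=\rho$ for $\rho\ge1$. Set
$$k_r(y)=c_{n,s}\big(r\chi(|y|/r)\big)^{-n-2s}.$$
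Then $k_r\le k_\rho\le K$ for $\rho\le r$, and $k_r=K$ outside $B_r$. Moreover,
$$k_r\asymp(r+|y|)^{-n-2s},\qquad|D^jk_r|\le C_j(r+|y|)^{-n-2s-j},\qquad|Lk_r|\le Cr^{-2s}k_r. \tag{2.3}$$
For the last bound, scale to $r=1$ and split the integral defining $Lk_1(y)$ at jump length $(1+|y|)/2$.

Let $L_r$ be the operator with kernel $K-k_r\ge0$, which is supported in $\overline B_r$. Let $\lambda_r=\int k_r=\lambda_1r^{-2s}$, and define $H_r=\partial_t-L_r+\lambda_r$. Then
$$H_rU=HU+k_r*U.$$
Put
$$M_r=k_r*w,\qquad G_r=g+k_r*v .$$
Thus $\partial_tG_r=M_r$, and
$$H_rw=M_r,\qquad H_rv=G_r\qquad\text{in }\Omega .$$
By Lemma 2.1, the continuous function $M_r$ is strictly positive in $\{t>0\}$.

**Lemma 2.2.** *Let $\delta\in(0,1]$ and $a_1,a_2>0$. Let $U_1,U_2$ be continuous near $\overline{Q_{2r}(z)}\subset\{t>0\}$. Suppose that in this closed cylinder*
$$U_1\ge0,\qquad U_2\le a_2r^{2s},\qquad U_2\le0\ \text{ off }\Omega.$$
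*Suppose also that $H_rU_1\ge a_1$ and $H_rU_2\le a_2$ in $\Omega\cap Q_{\delta r}(z)$. Then*
$$U_2(z)\le C(n,s,\delta)\,\frac{a_2}{a_1}\,U_1(z).$$

*Proof.* We only use that $\Omega$ is open, so by scaling we may take $z=0$ and $r=a_1=a_2=1$. Let $b=|x|^2/\delta^2+t^2/\delta^{4s}$. Then $b\ge1$ outside $Q_\delta$ and $H_1b\ge-C_\delta$ in $Q_\delta$. The function
$$W=(C_\delta+1)U_1-U_2+b$$
satisfies $H_1W\ge0$ in $O=\Omega\cap Q_\delta$, and $W\ge0$ in $\overline Q_2\setminus O$.

Suppose that $W$ is negative somewhere in $\overline Q_2$. For small $\varepsilon$, its mollification $W^\varepsilon$ then attains a negative minimum over $\overline Q_2$ in a fixed compact subset of $O$. At that point $0\le H_1W^\varepsilon\le\lambda_1W^\varepsilon<0$, a contradiction. Hence $W(0)\ge0$. ∎

**Corollary 2.3.** *Let $S=\mathbb R^n\times(t_1,t_2)$ with $t_1>0$, and let $Z\subset S$ be compact. There is a constant $C$ with the following property. If $U$ is bounded and continuous in $S$, with*
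$$U\le1\ \text{ in }S,\qquad U\le0\ \text{ in }S\setminus\Omega,\qquad HU\le1\ \text{ in }S\cap\Omega,$$
*then $U\le Cw$ on $Z$.*

*Proof.* Fix a small $r$. Near $Z$, inside $\Omega$, we have $H_rU\le1+\lambda_r$ and $H_rw=M_r\ge c>0$. Apply Lemma 2.2 with $U_1=w$ and $U_2=U$ at each point of $Z$. ∎

Taking for $U$ a small bump function supported in $\Omega$ shows that $w>0$ in $\Omega$. The corollary also gives, for $z$ in a compact subset of $\{t>0\}$ and small $\xi\in\mathbb R^{n+1}$,
$$|\nabla v(z)|\le Cw(z), \tag{2.4}$$
$$2v(z)-v(z+\xi)-v(z-\xi)\le C|\xi|^2w(z). \tag{2.5}$$
For (2.4), take $U=\pm c\,\partial_ev$. For (2.5), let $U$ be the left side times $c|\xi|^{-2}$. It is bounded above by (K2), and it is nonpositive off $\Omega$. In $\Omega$ it satisfies $HU\le c\|D^2g\|_\infty$, because $Hv=g$ at $z$ and $Hv\ge g$ at $z\pm\xi$.

Letting $\xi\to0$ in (2.5), we get $D^2_{x,t}v\ge-Cw$ locally.

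### 2.3. Proof of Theorem A, parts 1 and 2

Let $z_0=(x_0,t_0)\in\mathcal F$. By (2.4), near $z_0$ the function $v$ is nondecreasing in all directions $(y,\sigma)$ with $\sigma\ge C|y|$. We have $v(z_0)=0$, and $z_0$ is a limit of points of $\Omega$. Therefore
$$|\Gamma(x)-t_0|\le C|x-x_0|\qquad\text{near }x_0 .$$
So $\Gamma(x_0)=t_0$, and $x_0$ is an interior point of $\mathcal U$. Conversely, $(x,\Gamma(x))\in\mathcal F$ for every $x\in\mathcal U$. This proves part 1.

Since $w>0$ in $\Omega$, for small $\varepsilon>0$ the equation $v(x,\Gamma_\varepsilon(x))=\varepsilon$ defines $C^1$ functions $\Gamma_\varepsilon\downarrow\Gamma$ on a fixed ball around $x_0$. They satisfy
$$\nabla\Gamma_\varepsilon(x)=-\frac{\nabla v}{w}(x,\Gamma_\varepsilon(x)),\qquad|\nabla\Gamma_\varepsilon|\le C. \tag{2.6}$$

Put $t_\pm=\Gamma_\varepsilon(x\pm y)$ and $\bar t=(t_++t_-)/2$. Apply (2.5) at $(x,\bar t)$ with $\xi=(y,(t_+-t_-)/2)$. For some $t'$ between $\bar t$ and $\Gamma_\varepsilon(x)$, we obtain
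$$2\big(\bar t-\Gamma_\varepsilon(x)\big)w(x,t')=2v(x,\bar t)-2\varepsilon\le C|y|^2w(x,\bar t).$$
As $y\to0$, the ratio $w(x,\bar t)/w(x,t')$ tends to $1$. Hence, at every $x$,
$$\limsup_{y\to0}\frac{\Gamma_\varepsilon(x+y)+\Gamma_\varepsilon(x-y)-2\Gamma_\varepsilon(x)}{|y|^2}\le C,$$
with $C$ independent of $\varepsilon$. So $\Gamma_\varepsilon-\frac C2|x|^2$ is concave, and so is $\Gamma-\frac C2|x|^2$. This proves part 2. ∎

## 3. The boundary Harnack estimate

Fix a compact set $Z\subset\{t>0\}$. In this section $c$ and $C$ are universal, while $r_0$, $c_*$ and $C_*$ may also depend on $u$ and $Z$. Cylinders are centered at a point $z_0\in Z$ unless indicated otherwise, and we write
$$m(r)=M_r(z_0).$$

**Lemma 3.1.** *There is $r_0\in(0,1)$ such that the following hold for $\rho\le r\le r_0$.*

1. *$0<c_*\le m(r)\le m(\rho)\le C(r/\rho)^{n+2s}m(r)$.*
2. *In $Q_{8r}$, $\;r|\nabla M_r|+r^{2s}|\partial_tM_r|\le CM_r$. Hence $c\,m(r)\le M_r\le Cm(r)$ there.*
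3. *In $Q_{8r}$, $\;w\le Cr^{2s}m(r)$ and $\partial_tw\ge-r^{-2s}w$.*

*Proof.* Part 1 and the bound on $\nabla M_r$ follow from (2.3) and $M_r\ge M_1>0$. By (2.2) and (2.3),
$$\partial_tM_r\le(Lk_r)*w\le Cr^{-2s}M_r .$$
For the lower bound, (2.5) gives $\partial_tw\ge-C_*w$ in a neighborhood of $Z$, and (K2) gives $\partial_tw\ge-C_*$ in the whole strip. So in a smaller neighborhood, independent of $r$,
$$\partial_tM_r\ge-C_*M_r-C_*\ge-r^{-2s}M_r ,$$
provided $r_0$ is small. This proves part 2 and the second claim in part 3. Finally, (2.2) with $\sigma=r^{2s}$ gives $w(x,t)\le Cr^{2s}M_r(x,t-r^{2s})\le Cr^{2s}m(r)$. ∎

**Proposition 3.2.** *There is a universal $\alpha_0>0$ such that, for all $z_0\in Z$ and $r\le r_0$,*
$$\operatorname*{osc}_{\Omega\cap Q_r(z_0)}\frac{\nabla v}{w}\le C_*r^{\alpha_0}.$$

*Proof.* Let $U=\partial_ev$ with $|e|=1$. Put $r_j=2^{-j}r_0$ and $m_j=m(r_j)$, and define
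$$M^j=M_{r_j},\qquad\Phi^j=\partial_eg+k_{r_j}*U,\qquad\kappa_j=k_{r_{j+1}}-k_{r_j}.$$
Then $H_{r_j}U=\Phi^j$ in $\Omega$. The kernel $\kappa_j$ is smooth, nonnegative and supported in $\overline B_{r_j}$, and
$$\Phi^{j+1}=\Phi^j+\kappa_j*U,\qquad M^{j+1}=M^j+\kappa_j*w. \tag{3.1}$$

Let $I_j=[a_j,b_j]$ be the smallest interval such that
$$a_jw\le U\le b_jw\quad\text{and}\quad a_jM^j\le\Phi^j\le b_jM^j\qquad\text{in }Q_{4r_j}.$$
By (2.4) and Lemma 3.1, $I_0\subset[-C_*,C_*]$. By (3.1), $I_{j+1}\subset I_j$. It suffices to show that $\omega_j=b_j-a_j$ decays geometrically.

**Step 1.** *For $a\in I_i$ and $V=U-aw$,*
$$r_i|\nabla(\kappa_i*V)|+r_i^{2s}|\partial_t(\kappa_i*V)|\le C\omega_im_i\qquad\text{in }Q_{r_i}. \tag{3.2}$$

In $Q_{4r_i}$ we have $|V|\le\omega_iw\le C\omega_ir_i^{2s}m_i$. Since $\|\nabla\kappa_i\|_{L^1}\le Cr_i^{-2s-1}$, the gradient bound follows.

The functions $V^\pm=\omega_iw\pm V$ are nonnegative in $Q_{4r_i}$ and vanish off $\Omega$. They satisfy $H_{r_i}V^\pm\le2\omega_iM^i$ in $\Omega\cap Q_{4r_i}$. By (T1),
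$$(\partial_t-L_{r_i})V^\pm\le C\omega_im_i\qquad\text{in all of }Q_{3r_i}.$$
We convolve this with $\kappa_i$. We have $\|\kappa_i\|_{L^1}\le Cr_i^{-2s}$, and $L_{r_i}\kappa_i$ is supported in $\overline B_{2r_i}$ with $L^1$ norm at most $Cr_i^{-4s}$. Therefore
$$\partial_t(\kappa_i*V^\pm)\le Cr_i^{-2s}\omega_im_i\qquad\text{in }Q_{r_i}.$$
By Lemma 3.1(3), $\partial_t(\kappa_i*w)\ge-Cr_i^{-2s}m_i$ there. Since $\pm V=V^\pm-\omega_iw$, this proves (3.2).

**Step 2.** Let $\nu=\min\{1,2s\}$ and $a\in I_j$. By (3.1),
$$\Phi^j-aM^j=\Phi^0-aM^0+\sum_{i<j}\kappa_i*(U-aw).$$
The function $\Phi^0=\partial_eg+(\partial_ek_{r_0})*v$ is Lipschitz in $(x,t)$, and so is $M^0$ in $Q_{r_0}$. We now use (3.2) and $c_*\le m_i\le m_j$. For $\delta\le1$ we get
$$\operatorname*{osc}_{Q_{\delta r_j}}(\Phi^j-aM^j)\le\delta^\nu m_j\Big(C_*2^{-\nu j}+C\sum_{i<j}2^{-\nu(j-i)}\omega_i\Big). \tag{3.3}$$

**Step 3.** Put $\bar\omega_j=\Lambda2^{-\alpha_0j}$, where $\alpha_0\le\nu/2$ and $\Lambda\ge C_*$ will be chosen below. Suppose that $\omega_i\le\bar\omega_i$ for all $i\le j$. Then the right side of (3.3) is at most $C\delta^\nu\bar\omega_jm_j$.

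Let $q=\Phi^j(z_0)/M^j(z_0)$, which lies in $I_j$. For a small universal $\delta$ we obtain
$$|\Phi^j-qM^j|\le\tfrac14\bar\omega_jM^j\qquad\text{in }Q_{\delta r_j}.$$
Take an interval $[a,b]\supset I_j$ of length $\bar\omega_j$. Replacing $e$ by $-e$ if necessary, we may assume $q-a\ge\bar\omega_j/2$. Then $V=U-aw$ is nonnegative in $Q_{4r_j}$, and
$$\Phi^j-aM^j\ge\tfrac14\bar\omega_jM^j\qquad\text{in }Q_{\delta r_j}. \tag{3.4}$$
In $\Omega$, the left side of (3.4) equals $H_{r_j}V$.

Choose a universal $\delta'>0$ so small that $Q_{\delta'r_j}(z)\subset Q_{\delta r_j}$ and $\overline{Q_{2r_j}(z)}\subset Q_{4r_j}$ for all $z\in Q_{\delta'r_j}$. At each such $z$, apply Lemma 2.2 with
$$U_1=V,\qquad U_2=w,\qquad a_1=c\,\bar\omega_jm_j,\qquad a_2=Cm_j.$$
Its hypotheses hold by (3.4) and Lemma 3.1. It gives
$$U-aw\ge c\,\bar\omega_jw\qquad\text{in }Q_{\delta'r_j}.$$

Choose a universal integer $N$ with $4\cdot2^{-N}\le\delta'$. Since $V\geq0$ in $Q_{4r_j}$, we also have in $Q_{4r_{j+N}}$
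$$\Phi^{j+N}-aM^{j+N}=\Phi^j-aM^j+(k_{r_{j+N}}-k_{r_j})*V\ge\tfrac14\bar\omega_jM^j\ge c\,\bar\omega_jM^{j+N}.$$
Therefore $I_{j+N}\subset[a+c\,\bar\omega_j,\,b]$, and $\omega_{j+N}\le(1-c)\bar\omega_j$.

The constants $c$ and $N$ do not depend on $\alpha_0$ or $\Lambda$. Choose $\alpha_0$ with $2^{-\alpha_0N}\ge1-c$. Then choose $\Lambda$ so large that $\omega_j\le\bar\omega_j$ for $j<N$. By induction, $\omega_j\le\bar\omega_j$ for all $j$. ∎

**Proof of Theorem A, part 3.** By (2.6), the point $(x',\Gamma_\varepsilon(x'))$ lies in a cylinder centered at $(x,\Gamma_\varepsilon(x))$ of radius at most $C_*|x-x'|^{\min\{1,1/(2s)\}}$. Both points lie in $\Omega$. By Proposition 3.2 and (2.6), the functions $\nabla\Gamma_\varepsilon$ are locally bounded in $C^\alpha$, uniformly in $\varepsilon$, with $\alpha=\alpha_0\min\{1,\frac1{2s}\}$. Let $\varepsilon\to0$. ∎

## 4. Singular points are critical points

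We prove part 4 of Theorem A. Let $s\ge\frac12$ and $z_0=(x_0,t_0)\in\mathcal F$.

**Regular points are not critical.** For $s=\frac12$, the space-time normal to $\mathcal F$ at a regular point has a nonzero spatial component [FRS1, Corollary 1.3]. For $s>\frac12$, [BFR, Theorem 1.1] gives at a regular point
$$v(z)=c_0\big((x-x_0)\cdot e+a(t-t_0)\big)_+^{1+s}+o(|z-z_0|^{1+s}),\qquad c_0>0,\ |e|=1 .$$
If $\nabla\Gamma(x_0)=0$, evaluating this at $(x_0+re,\Gamma(x_0+re))$ gives $0=c_0r^{1+s}+o(r^{1+s})$, which is impossible.

**Noncritical points are regular.** Let $p=\nabla\Gamma(x_0)\ne0$. By semiconcavity,
$$\Gamma(x)\le t_0+p\cdot(x-x_0)+\Lambda|x-x_0|^2$$
near $x_0$, for all large $\Lambda$. Fix such a $\Lambda$, and put
$$x_1=x_0-\frac p{2\Lambda},\qquad R(t)^2=\frac{|p|^2}{4\Lambda^2}+\frac{t-t_0}\Lambda .$$
If $\Lambda$ is large enough, then $B_{R(t)}(x_1)\times\{t\}\subset\Omega$ for $t$ near $t_0$. For $\theta\in[\frac{1+s}2,1)$ define
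$$\Psi(x,t)=\big(R(t)^2-|x-x_1|^2\big)_+^\theta .$$
We claim that $H\Psi$ is bounded above in $\{\Psi>0\}$ if $\theta$ is close to $1$.

The function $\psi=(1-|x|^2)_+^s$ has $L\psi$ constant in $B_1$ [Ge]. With $q=\theta/s>1$ and $x\in B_1$,
$$L(\psi^q)(x)=q\psi^{q-1}L\psi(x)+\int\Big[\psi^q(y)-\psi^q(x)-q\psi^{q-1}(x)\big(\psi(y)-\psi(x)\big)\Big]K(y-x)\,dy .$$
The bracket is nonnegative by convexity. Let $d=1-|x|$ be small. Consider the points $y$ in a fixed narrow cone with vertex $x$ around the direction $-x$, with $C_0d\le|y-x|\le c$. These satisfy $1-|y|\ge|y-x|/2$. If $C_0$ is large, the bracket is therefore at least $\frac12\psi^q(y)\ge c|y-x|^\theta$ there. Integrating, we get
$$L(\psi^q)\ge\frac{c}{2s-\theta}\,d^{\theta-2s}-C_\theta\qquad\text{in }B_1,$$
with $c$ independent of $\theta$.

Now rescale, and let $d=R(t)-|x-x_1|$. Then
$$H\Psi\le Cd^{\theta-1}-\frac{c}{2s-\theta}\,d^{\theta-2s}+C_\theta\qquad\text{in }\{\Psi>0\},$$
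with $c$ and $C$ independent of $\theta$. If $s>\frac12$, this is bounded above for every $\theta$. If $s=\frac12$, it is bounded above for $\theta$ close to $1$. This proves the claim.

By (T1) and Corollary 2.3, $w\ge c\Psi$ near $z_0$. Integrating in time at $x=x_0-rp/|p|$ gives $v(x,t_0)\ge cr^{1+\theta}$ for small $r$. Since $1+\theta<2$, the point $z_0$ is regular. This completes the proof of Theorem A. ∎

## 5. A dichotomy at singular points

We work in a small ball compactly contained in $\mathcal U$. Constants may now depend on $u$ and on this ball. By semiconcavity,
$$\Gamma(y)\le\Gamma(x)+C|y-x|^2\quad(x\in\Sigma),\qquad|\Gamma(y)-\Gamma(x)|\le C|y-x|^2\quad(x,y\in\Sigma). \tag{5.1}$$
Fix a singular point and translate it to $(0,0)$. Put
$$m(r)=M_r(0,0),\qquad\tau(r)=\sup_{B_r}|\Gamma|.$$
We call the point **flat** if $\tau(r)=O(r^\beta)$ for some $\beta>2s$. By Theorem A, every singular point is flat when $s\le\frac12$.

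The constants in Lemmas 5.1–5.3 are uniform with respect to the chosen singular point.

**Lemma 5.1.** *Let $(x,t)$ be near the origin and let $r$ be small.*

(a) *If $t\le\Gamma(x)$, then $G_r(x,t)\le0$.*

(b) *If $t\ge\Gamma(x)$ and $\delta\in(0,1]$, then*
$$\sup_{B_{\delta r}(x)}G_r(\cdot,t)\ge-C\delta^{-2}r^{-2s}\sup_{B_{2r}(x)}v(\cdot,t).$$

(c) *If $0<\sigma\le r^{2s}$ and $\Gamma\ge-\sigma$ in $B_r(x)$, then*
$$w\le C\sigma M_r(x,0)\quad\text{and}\quad v\le C\sigma^2M_r(x,0)\qquad\text{in }B_{r/2}(x)\times[-\sigma,\sigma].$$

*Proof.* Part (a) follows from (2.1) and $k_r\le K$.

For (b), by continuity we may assume $v(x,t)>0$. Let $S=\sup_{B_{2r}(x)}v(\cdot,t)$. The function $y\mapsto v(y,t)-S|y-x|^2/(\delta r)^2$ attains a positive maximum over $\overline B_{2r}(x)$ at some $y_1\in B_{\delta r}(x)$. Then $(y_1,t)\in\Omega$, and $L_rv\le C\delta^{-2}r^{-2s}S$ at this point. There we also have $G_r=H_rv\ge-L_rv$.

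For (c), note that $w(\cdot,-\sigma)=0$ in $B_r(x)$. For $y\in B_{r/2}(x)$, $y'\notin B_r(x)$ and $0<\sigma'\le2\sigma$, we have $p_{\sigma'}(y-y')\le C\sigma k_r(x-y')$. So (2.2) and Lemma 3.1 give $w\le C\sigma M_r(x,-\sigma)\le C\sigma M_r(x,0)$. Integrating in time gives the bound on $v$. ∎

Define the excess
$$E(r)=r^2+\frac{r^2}{m(r)}\int\frac{v(y,0)}{(r+|y|)^{n+2s+2}}\,dy .$$

**Lemma 5.2.** *There are $\varepsilon_0,r_1>0$ such that the origin is flat whenever $E(r)\le\varepsilon_0r^{2s}$ for some $r\le r_1$.*

*Proof.* Write $m=m(r)$, $E=E(r)$ and $G=G_r(\cdot,0)$. By (5.1), $\Gamma\le C_0r^2$ in $B_{3r}$. We take $r_1$ so small that $C_0r^2\le r^{2s}$. By (2.3) and $m\ge c_*$,
$$|D^2G|\le CmE/r^2\qquad\text{in }B_{3r}. \tag{5.2}$$

By (2.5) and Lemma 3.1, the function $v(x,0)+Cr^{2s}m|x|^2$ is convex in $B_{5r}$. Its supremum over $B_{4r}$ is therefore controlled by its average over $B_{5r}$, which is at most $Cr^{2s}mE$. Since $w\le Cr^{2s}m$, it follows that
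$$v\le Cr^{2s}mE\qquad\text{in }B_{4r}\times[-r^{2s},C_0r^2].$$
Lemma 5.1(b) now gives
$$\sup_{B_r(x)}G_r(\cdot,t)\ge-CmE\qquad\text{if }|x|\le2r,\quad\max\{\Gamma(x),-r^{2s}\}\le t\le C_0r^2. \tag{5.3}$$

Recall that $\partial_tG_r=M_r\asymp m$ in this region. Taking $t=C_0r^2$ in (5.3), we get $\sup_{B_r(x)}G\ge-CmE$ for all $|x|\le2r$. Also $G(0)\le0$, by Lemma 5.1(a). If $\nabla G(0)\neq0$, choose $x=-2r\nabla G(0)/|\nabla G(0)|$. By (5.2),
$$G\le-r|\nabla G(0)|+CmE\qquad\text{in }B_r(x).$$
Hence $r|\nabla G(0)|\le CmE$. Using (5.2) again, $G\le CmE$ in $B_{3r}$.

Now let $x\in B_r$ with $\Gamma(x)<0$, and take $t=\max\{\Gamma(x),-r^{2s}\}$. Then $G_r(\cdot,t)\le CmE-cm|t|$ in $B_{3r}$, so (5.3) gives $|t|\le CE$. If $\varepsilon_0$ is small, this forces $t=\Gamma(x)$. We have shown that
$$\tau(r)\le CE(r). \tag{5.4}$$

By (5.4) and Lemma 5.1(c), $v(\cdot,0)\le CE^2m$ in $B_{r/2}$. For $\theta\in(0,1)$, split the integral defining $E(\theta r)$ at $|y|=r/2$ and use $m(\theta r)\ge m$. This gives
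$$E(\theta r)\le C\theta^2E+C(\theta r)^{-2s}E^2 .$$
In terms of $e(r)=r^{-2s}E(r)$, it reads
$$e(\theta r)\le C\theta^{2-2s}e(r)+C\theta^{-4s}e(r)^2.$$
Choose first $\theta$ and then $\varepsilon_0$ so small that $e(\theta r)\le e(r)/2$. Iterating and using (5.4), we get $\tau(\theta^jr)\le C2^{-j}(\theta^jr)^{2s}$ for all $j$. So the origin is flat. ∎

The next lemma is a quantitative form of unique continuation. It uses the fact that $\Delta K>0$ away from the origin.

**Lemma 5.3.** *Let $\gamma=\frac{1-s}{n+4}$. There are $C,r_2>0$ such that, if the origin is not flat and $r\le r_2$, then $\Sigma\cap B_r$ lies within distance $Cr^{1+\gamma}$ of a hyperplane through $0$.*

*Proof.* By (5.1) and semiconcavity, $|\Gamma|\le\sigma:=C_0r^2$ on the convex hull of $\Sigma\cap B_r$, for some $C_0\ge1$. Put $\rho=r^{1+\gamma}$. By John's theorem, a bounded convex set containing no ball of radius $\rho$ lies in a slab of width $C_n\rho$. It therefore suffices to show that the origin is flat if the convex hull contains a ball $B_\rho(x_1)$ and $r$ is small.

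Put $\rho'=\rho/16$, $M=M_\rho(x_1,0)$ and $G=G_{\rho'}(\cdot,0)$. Since $2s(1+\gamma)<2$, we have $\sigma\le(\rho')^{2s}$ for small $r$. By Lemmas 5.1(c) and 3.1,
$$v\le C\sigma^2M,\qquad 0\le\partial_tG_{\rho'}\le CM\qquad\text{in }B_{\rho/2}(x_1)\times[-\sigma,\sigma].$$
Lemma 5.1(a) at time $-\sigma$ then gives $G\le C\sigma M$ in $B_{\rho/2}(x_1)$. Lemma 5.1(b) at $(x_1,\sigma)$ gives a point $x_2\in\overline B_{\rho'}(x_1)$ with $G(x_2)\ge-C\sigma M$. Comparing $G(x_2)$ with the average of $G$ over $B_{\rho/8}(x_2)$, we find $x_3\in B_{\rho/4}(x_1)$ with
$$\Delta G(x_3)\le C\sigma M/\rho^2 .$$

On the other hand, $\Delta k_{\rho'}(y)=\Delta K(y)=c|y|^{-n-2s-2}$ for $|y|>\rho'$, with $c>0$. Hence
$$\Delta G(x_3)\ge-C-C\rho^{-2s-2}\sigma^2M+c\int_{|y-x_1|\ge\rho/2}\frac{v(y,0)\,dy}{(\rho+|y-x_1|)^{n+2s+2}} .$$
The same integral over $B_{\rho/2}(x_1)$ is at most $C\rho^{-2s-2}\sigma^2M$. Since $\rho^2\le\sigma\le\rho^{2s}$ and $M\ge c_*$, we conclude that
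$$\int_{\mathbb R^n}\frac{v(y,0)\,dy}{(\rho+|y-x_1|)^{n+2s+2}}\le\frac{C\sigma M}{\rho^2}.$$

Finally, $\rho+|y-x_1|\le r+|y|$ and $M\le C(r/\rho)^{n+2s}m(r)$. Thus
$$E(r)\le Cr^2(r/\rho)^{n+2s+2}\le Cr^{1+s}=Cr^{1-s}\,r^{2s}.$$
For small $r$, Lemma 5.2 shows that the origin is flat. ∎

**Lemma 5.4.** *Assume* (A$_\ell$)*, and suppose that the origin is flat. Then either $\Gamma(x)=O(|x|^\ell)$, or*
$$\Gamma(x)=P(x)+o(|x|^k)$$
*for a nonzero homogeneous polynomial $P$ of degree $k$, with $2\le k<\ell$.*

*Proof.* Suppose that $\tau(r)=O(r^\beta)$ with $\beta>2s$. By Lemma 5.1(c), $w(\cdot,0)\le Cr^\beta m(r)$ in $B_r$. Therefore
$$0\le m(r/2)-m(r)=\big((k_{r/2}-k_r)*w\big)(0,0)\le Cr^{\beta-2s}m(r).$$
So $m(r)$ stays bounded as $r\downarrow0$, and it increases to
$$a=\int K(y)\,w(y,0)\,dy\in(0,\infty).$$
By dominated convergence and Lemma 3.1(2), $M_r=a+o(1)$ uniformly on $B_{2r}\times\{|t|\le\tau(r)\}$. By Lemma 5.1(c), $v\le Cr^{2\beta}$ on $B_{4r}\times\{|t|\le\tau(r)\}$.

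Apply Lemma 5.1(a) and (b) at $(x,\Gamma(x))$ for $x\in B_r$, and use $\partial_tG_r=M_r$. We obtain
$$\begin{aligned}(a+o(1))\,\Gamma(x)&\le-G_r(x,0),\\ (a+o(1))\,\Gamma(x)&\ge-\sup_{B_{\delta r}(x)}G_r(\cdot,0)-C\delta^{-2}r^{2\beta-2s}.\end{aligned} \tag{5.5}$$

Choose a noninteger $\mu$ with $\beta+\frac12(\beta-2s)\le\mu\le2\beta-2s$. Then $0\le v(y,0)\le C\min\{1,|y|^{\mu+2s}\}$. For $|x|\le2r$ we claim that
$$\int k_r(x-y)\,v(y,0)\,dy=\sum_{|\iota|<\mu}\frac{x^\iota}{\iota!}\int(\partial^\iota K)(-y)\,v(y,0)\,dy+O(r^\mu),$$
where $\iota$ runs over multi-indices. Indeed, the region $|y|\le4r$ contributes $O(r^\mu)$ to every term. For $|y|>4r$ we have $k_r(x-y)=K(x-y)$. There the Taylor remainder is at most $Cr^{\lceil\mu\rceil}|y|^{-n-2s-\lceil\mu\rceil}$, which also contributes $O(r^\mu)$.

Put $\mu'=\min\{\mu,\ell\}$. Expanding $g$ as well, we find a polynomial $R$ of degree less than $\mu'$, independent of $r$, such that
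$$G_r(\cdot,0)=R+O(r^{\mu'})\qquad\text{in }B_{2r}.$$

Suppose that $R\not\equiv0$, and let $R_k$ be its homogeneous part of lowest degree. Divide (5.5) by $r^k$, let $r\to0$, and then let $\delta\to0$. This gives $\Gamma=-R_k/a+o(|x|^k)$. Since $\Gamma=o(|x|)$, we have $k\ge2$.

If $R\equiv0$, then (5.5) gives $\tau(r)=O(r^{\mu'})$. Either $\mu'=\ell$ and we are done, or we repeat the argument with $\mu$ in place of $\beta$. Each repetition multiplies $\beta-2s$ by at least $\frac32$, so the process stops. ∎

## 6. Proof of Theorem B

We say that $A\subset\mathbb R^n$ has a *tangent hyperplane* at $x\in A$ if all limits of $(y-x)/|y-x|$, as $y\to x$ in $A\setminus\{x\}$, lie in one hyperplane through the origin. The set of such points is covered by countably many Lipschitz hypersurfaces; see [Ma, Lemma 15.13]. For $n=1$ such points are isolated.

**Lemma 6.1.** *Let $A\subset\mathbb R^n$ be bounded and let $\gamma>0$. Suppose that for all $x\in A$ and $r\le r_2$, the set $A\cap B_r(x)$ lies within $Cr^{1+\gamma}$ of a hyperplane $\Pi(x,r)$ through $x$. Then $A$ is $(n-1)$-rectifiable.*

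*Proof.* If $n=1$, all points of $A$ are isolated. Let $n\ge2$.

For fixed $\delta$ and small $r$, the set $A\cap B_r(x)$ is covered by $C_n\delta^{1-n}$ balls of radius $\delta r$ centered on $A$. We iterate this with $\delta$ small. For every $\varepsilon>0$, it follows that $A$ is covered by $C_\varepsilon r^{1-n-\varepsilon}$ balls of radius $r$, for all $r\le1$.

Let $r=2^{-j}$. Call $x\in A$ *$j$-bad* if the angle between $\Pi(x,r)$ and $\Pi(x,r/2)$ exceeds $r^{\gamma/2}$. In that case $A\cap B_{r/2}(x)$ lies within $Cr^{1+\gamma/2}$ of an $(n-2)$-plane. It is then covered by $Cr^{-(n-2)\gamma/2}$ balls of radius $r^{1+\gamma/2}$. So the set of $j$-bad points has $(n-1)$-dimensional Hausdorff content at most
$$C_\varepsilon\, r^{1-n-\varepsilon}\,r^{-(n-2)\gamma/2}\,r^{(n-1)(1+\gamma/2)}=C_\varepsilon r^{\gamma/2-\varepsilon}.$$
For $\varepsilon<\gamma/2$ this is summable in $j$. Hence $\mathcal H^{n-1}$-almost every $x\in A$ is $j$-bad for only finitely many $j$. At such a point the hyperplanes $\Pi(x,2^{-j})$ converge, and $A$ has a tangent hyperplane. ∎

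The next lemma is a Sard-type argument of a known kind; see [FFR, Co, CCT]. We include its proof.

**Lemma 6.2.** *Let $1<k\le d$, and let $A$ be $d$-rectifiable. Suppose that $f:A\to\mathbb R$ satisfies $|f(x)-f(y)|\le C|x-y|^k$. Then $\mathcal H^{d-k}(f^{-1}(t))=0$ for almost every $t$.*

*Proof.* By Fatou's lemma, it suffices to cover $A$ by balls $B_i$ of arbitrarily small radii $r_i$ so that $\sum_ir_i^{d-k}\operatorname{osc}_{A\cap B_i}f$ is arbitrarily small. This is clearly possible if $\mathcal H^d(A)=0$.

By composing with Lipschitz parametrizations and extending $f$ to the closure, we may therefore assume that $A\subset\mathbb R^d$ is compact. We need only cover its density points.

Let $x$ be a density point and $\eta\in(0,1)$. For small $r$, every point of $B_r(x)$ is within $\eta r$ of $A$. So each point of $A\cap B_r(x)$ is joined to $x$ by a chain of at most $C/\eta$ points of $A$, with steps at most $3\eta r$. Hence
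$$\operatorname*{osc}_{A\cap B_r(x)}f\le C\eta^{k-1}r^k.$$
By Vitali's lemma, the density points are covered by such balls with $\sum r_i^d\le C$. The sum in question is then at most $C\eta^{k-1}$. ∎

**Proof of part 1.** The statement is local. By Lemmas 5.3 and 6.1, the non-flat points form an $(n-1)$-rectifiable set.

By Lemma 5.4, each flat point of $\Sigma\setminus\Sigma^\ell$ has a nonzero leading polynomial of some degree $k\in[2,\ell-1]$. Let $A_{k,j}$ be the set of such points $x$ of degree $k$ for which
$$|\Gamma(y)-\Gamma(x)|\le j|y-x|^k\qquad\text{whenever }|y-x|\le1/j.$$
These countably many sets cover the flat points of $\Sigma\setminus\Sigma^\ell$.

Let $x\in A_{k,j}$ have leading polynomial $P$. Suppose that $x_i\to x$ in $A_{k,j}$, with $r_i=|x_i-x|>0$ and $(x_i-x)/r_i\to e$. Apply the defining inequality at $x_i$ with $y=x_i+r_i\xi$, divide by $r_i^k$, and pass to the limit. We get
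$$|P(e+\xi)-P(e)|\le j|\xi|^k\qquad\text{for all }\xi\in\mathbb R^n.$$
So the part of degree $k-1$ in $\xi$ vanishes, which means that $\partial_eP\equiv0$. The vectors $e$ with this property form a proper subspace. Thus $A_{k,j}$ has a tangent hyperplane at each of its points, and it is $(n-1)$-rectifiable.

**Proof of parts 2 and 3.** By part 1 and (5.1), $\Sigma\setminus\Sigma^\ell$ is a countable union of $(n-1)$-rectifiable sets on which
$$|\Gamma(x)-\Gamma(y)|\le C|x-y|^2.$$
The set $\Sigma^\ell$ is a countable union of subsets of $\mathbb R^n$ of diameter at most $1$ on which
$$|\Gamma(x)-\Gamma(y)|\le C|x-y|^\ell\le C|x-y|^3.$$
These bounds give $\dim_{\mathcal H}\Gamma(\Sigma)\le\max\{\frac{n-1}2,\frac n\ell\}$. This proves part 3, and also part 2 for $n\le2$.

For $n\ge3$, apply Lemma 6.2 with $(d,k)=(n-1,2)$ to the first family and with $(d,k)=(n,3)$ to the second. We get $\mathcal H^{n-3}(\Sigma_t)=0$ for almost every $t$. For $n=3$ this means that $\Sigma_t=\emptyset$. ∎

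## 7. Proof of Theorem C

It suffices to take $n=1$, since a solution that depends only on $x_1$ solves (1.1) in every dimension.

Let $\varphi_0\in C_c^\infty(\mathbb R)$ be even and nonpositive, with $\varphi_0=-x^2$ near $0$. Let $\zeta$ be smooth, even and positive away from $0$, with $\zeta=x^4$ near $0$ and $\zeta=1$ outside a compact set. For $\delta\in[0,1]$, let $u_\delta$ be the solution with obstacle $\varphi_\delta=\varphi_0+\delta\zeta$. For $\delta>0$ put $t_0=\Gamma(0)$. Constants without the subscript $\delta$ are independent of $\delta$.

**Step 1: $t_0$ is finite, and $t_0\to\infty$ as $\delta\to0$.** We have $u_\delta(0,t)\ge(p_t*\varphi_\delta)(0)\to\delta$ as $t\to\infty$. Since $\varphi_\delta(0)=0$, this gives $t_0<\infty$.

Fix $T>0$. We have $u_0\le0$ and $u_0(0,t)=0$. By Lemma 2.1, $u_0(\cdot,T)\not\equiv0$. Hence $Lu_0(\cdot,T)\le-c_T<0$ on some interval $J$ around $0$. Since $Lu_0\ge0$ outside the contact set, the points of $J$ are contact points up to time $T$. By monotonicity in $t$, $Hu_0=-Lu_0\ge c_T$ on $J\times(0,T]$.

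Choose $\Lambda>0$ with $\Lambda\zeta\ge L\zeta$ outside $J$. For small $\delta$, the function $u_0+\delta e^{\Lambda t}\zeta$ is a supersolution for $H$ up to time $T$, and it lies above $\varphi_\delta$. It therefore lies above $u_\delta$. So $u_\delta(0,T)=0$, that is, $t_0\ge T$.

By symmetry and Theorem A, $0\in\Sigma$ and $\Gamma(y)\le t_0+C_\delta y^2$ near $0$.

**Step 2: bounds for $w$.** By (T1) and (T2),
$$\|v(\cdot,\sigma)\|_{L^1}\le\sigma\|g_+\|_{L^1}\le C\sigma,\qquad v(\cdot,t+\sigma)-v(\cdot,t)\le p_t*v(\cdot,\sigma).$$
So $w(\cdot,t)\le Ct^{-1/(2s)}$. Therefore $\varepsilon:=\sup_{\{t\ge t_0-1\}}w$ tends to $0$ as $\delta\to0$.

Recall that $c_s|x|^{2s-1}$, with $c_s>0$, is the fundamental solution of $L$ on $\mathbb R$. Also $L|x|=c|x|^{1-2s}$ with $c>0$. Let $b$ be smooth and positive away from $0$, equal to $|x|^{2s-1}-|x|$ near $0$, and constant near infinity. Then $-Lb\ge1$ for $0<|x|<x_*$, if $x_*$ is small.

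For a large constant $C_1$, compare $w$ with $\varepsilon\big(C_1b(x)+(t-t_0)^2\big)$ on $\mathbb R\times[t_0-1,t_0]$. This function is a supersolution where $0<|x|<x_*$. It dominates $w$ where $x=0$, where $|x|\ge x_*$, and at $t=t_0-1$. Hence
$$w(y,t)\le C\varepsilon\big(|y|^{2s-1}+(t-t_0)^2\big)\qquad\text{for }t_0-1\le t\le t_0. \tag{7.1}$$
Using (2.2), we deduce
$$w(y,t_0+\sigma)\le C\varepsilon\min\big\{1,(|y|+\sigma^{1/(2s)})^{2s-1}\big\}\qquad\text{for }\sigma\ge0. \tag{7.2}$$

**Step 3: conclusion.** For $x>0$ let
$$N_x(y)=|y+x|^{2s-1}+|y-x|^{2s-1}-2|y|^{2s-1}.$$
By concavity, $N_x\le0$ for $|y|\ge x$. Also $|N_x|\le Cx^{2s-1}$ for $|y|\le2x$, and $|N_x|\le Cx^2|y|^{2s-3}$ for $|y|\ge2x$. In particular $N_x\in L^1$. Write $u=u_\delta$. Since $u(\cdot,t)$ is even and bounded in $C^{1+s}$,
$$2\big(u(x,t)-u(0,t)\big)=c_s\int N_x(y)\,Lu(y,t)\,dy .$$

Take $t=t_0+2C_\delta x^2$, with $x$ so small that $(t-t_0)^{1/(2s)}\le x$. For $|y|\le x$ we have $(y,t)\in\Omega$, so $Lu=w$. For $|y|\ge x$ we have $Lu\le w$ and $N_x\le0$. Hence $N_xLu\ge-|N_x|w$ everywhere. By (7.2),
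$$u(x,t)-u(0,t)\ge-C\varepsilon\Big(x^{4s-1}+x^2\int\min\{1,|y|^{2s-1}\}\,|y|^{2s-3}\,dy\Big)\ge-C\varepsilon x^2 .$$
The last step uses $s>\frac34$.

Fix $\delta$ so small that $C\varepsilon\le\frac14$. We have $u(0,t)\ge0$ and $\varphi_\delta(x)=-x^2+\delta x^4$, so $v(x,t)\ge x^2/2$ for small $x$.

By (7.1), (7.2) and the Lipschitz continuity of $\Gamma$, we have $w(x,\cdot)\le Cx^{2s-1}$ on $[\Gamma(x),t]$ for small $x$. Therefore
$$\tfrac12x^2\le v(x,t)\le Cx^{2s-1}\big(t_0+2C_\delta x^2-\Gamma(x)\big).$$
Since $3-2s<2$, this gives $t_0-\Gamma(x)\ge cx^{3-2s}$ for small $x>0$. As $\Gamma$ is even, the theorem follows. ∎

In this example $3-2s<2s$, so the origin is a singular point that is not flat.
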